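\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\pf}{\par\noindent\textbf{Proof.~}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{proper}[thm]{Properties}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\title{Constant mean curvature hypersurfaces in $\HH^n\times\R$ and $\Ss^n\times\R$,\\ index one and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

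\begin{document}
\maketitle

\begin{abstract}
\noindent We classify the closed immersed hypersurfaces with constant mean curvature which are stable, or merely have index at most one, in $\HH^n\times\R$ and $\Ss^n\times\R$, for every $n\ge3$. They are rotation spheres or slices. In $\Ss^n\times\R$, we show that the stable spheres are cut out by a single threshold for the mean curvature. The classification follows from a symmetry theorem which holds in the product of a space form of dimension at least three with an arbitrary Riemannian manifold. We also apply this theorem to products of hyperbolic spaces and to capillary hypersurfaces in a slab.
\end{abstract}

\section{Introduction}

This paper deals with closed hypersurfaces of constant mean curvature $h$ immersed in a product $\MM^n\times B$, where $\MM^n$ is one of $\HH^n$, $\R^n$, $\Ss^n$.

In a simply connected space form, such a hypersurface is stable for volume preserving variations only if it is a geodesic sphere (\cite{BC84,BCE88}). R.~Souam \cite{So10} extended this classification to $\Ss^2\times\R$, and to $\HH^2\times\R$ when $h\ge\sqrt2$. J.~Espinar and P.~Mira \cite{EM26} recently obtained it in the Heisenberg group. These extensions concern surfaces and go through a control of the genus. In $\HH^n\times\R$ and $\Ss^n\times\R$, the candidates are the rotation spheres of \cite{HH89,Pe04}, whose stability is studied by R.~de Lima, M.~Elbert and B.~Nelli in \cite{LEN23}. As far as we know, the existence of other stable immersions was an open problem for every $n\ge3$. We solve it here.

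In Section~\ref{S-ex}, we compute the index of the rotation spheres $\cS_h$ and decide which ones are stable. We prove that the area of $\cS_h\subset\Ss^n\times\R$ has exactly one critical point $h_n$, so that $\cS_h$ is stable if and only if $h\ge h_n$ (Theorem~\ref{T-spheres}). This was known for $n=2$ (\cite{So10}) and conjectured for $n\ge3$ in \cite{LEN23}.

In Section~\ref{S-sym}, we prove the main result. For $n\ge3$ and any Riemannian manifold $B$, a closed hypersurface with constant mean curvature and index at most one in $\MM^n\times B$ is invariant under the rotations about some point of $\MM^n$ (Theorem~\ref{T-main}). No assumption is made on embeddedness, topology or the size of $h$.

Our computation of the index of $\cS_h$ follows the proof by P.~B\'erard and R.~Sa Earp \cite{BS08} that the catenoids of $\HH^n\times\R$ have index one. They observe that the Killing field of a horizontal translation induces, on a rotation hypersurface, a Jacobi field which is a positive function times a first spherical harmonic. Only the radial part of the Killing field is seen there. On a hypersurface which is not rotational, the \emph{angular} parts of these Killing fields give $n$ test functions whose second variations have a negative sum.

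Summing second variations over the conformal fields of a sphere goes back to \cite{Si68,LS73}, and balancing test functions by a topological argument to \cite{He70}. The closest earlier argument we know is that of D.~Kalaj \cite{Ka26}. He traces the second variation of perimeter over volume preserving deformations centred at a geometric median, to prove that isoperimetric regions in non-compact rank one symmetric spaces are balls. Our vector fields are tangent to the orbits of the rotation group. This is why the factor $B$, the value of $h$ and the self-intersections play no role.

In Section~\ref{S-app}, we deduce the classification in $\HH^n\times\R$ and $\Ss^n\times\R$ (Theorem~\ref{T-class}), and the uniqueness of spherical isoperimetric regions in $\Ss^n\times\R$, left open in \cite{LEN23} (Corollary~\ref{C-iso}). In a product of hyperbolic and Euclidean spaces with one factor of dimension at least $3$, we show that index one forces the hypersurface to be an embedded, fully symmetric sphere (Theorem~\ref{T-prod}). We finally prove that stable capillary hypersurfaces in a slab of $\R^{n+1}$, $n\ge3$, are rotational, for arbitrary contact angles (Theorem~\ref{T-slab}). The results of A.~Ainouz and R.~Souam \cite{AS16} for slabs assume either $n=2$ and genus zero, or right angles and embedded boundary components.

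Our symmetry argument gives no information when $n=2$. In particular, we do not improve Souam's result in $\HH^2\times\R$.

\section{General framework}

\subsection{Notations}

Let $\epsilon\in\{-1,0,1\}$ be the curvature of $\MM^n$, and let $s(r)$ be $\sinh r$, $r$ or $\sin r$ accordingly. We put $m:=n-1$. A point $p\in\MM^n$ gives polar coordinates $(r,\omega)$, with $\omega$ in the unit sphere $S^m\subset T_p\MM^n$. The metric of $\Mh:=\MM^n\times B$ then reads
\[
dr^2+s^2(r)\,g_S+g_B .
\]
The \emph{axis} of $p$ is the set $\{s(r)=0\}$, that is $\{p\}\times B$ if $\epsilon\le0$, and $\{\pm p\}\times B$ if $\epsilon=1$. The \emph{orbits} are the spheres on which $r$ and the point of $B$ are fixed.

For $a\in T_p\MM^n$, let $\omega_a:=\bra\omega,a\ket$. Let $Y_a$ be the gradient of $\omega_a$ on $(S^m,g_S)$, viewed as a vector field on $\Mh$ which is tangent to the orbits and does not depend on the other coordinates. For a unit vector $a$, we have
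\begin{equation}\label{E-Y}
|Y_a|^2=s^2(1-\omega_a^2),\qquad \operatorname{grad}\omega_a=s^{-2}Y_a,\qquad \dv Y_a=-m\,\omega_a .
\end{equation}
The field $Y_a$ extends by zero to a Lipschitz field across the axis. The Killing field of the translations along the geodesic through $p$ with direction $a$ is
\begin{equation}\label{E-K}
\cK_a=\omega_a\,\partial_r+\frac{s'}{s}\,Y_a .
\end{equation}

\subsection{Jacobi operator, index, stability}

Except in Theorem~\ref{T-slab}, $\Sigma\looparrowright\Mh$ denotes a closed connected immersed hypersurface, with unit normal field $N$ and constant mean curvature $h:=\dv_\Sigma N$ (the sum of the principal curvatures). Its Jacobi operator and index form are
\[
J:=-\Delta_\Sigma-|A|^2-\mathrm{Ric}(N,N),\qquad Q(u):=\int_\Sigma uJu ,
\]
and $Q$ extends to $H^1(\Sigma)$. The \emph{index} of $\Sigma$ is the number of negative eigenvalues of $J$. We call $\Sigma$ \emph{stable} if $Q(u)\ge0$ whenever $\int_\Sigma u=0$. A stable hypersurface has index at most one. A \emph{Jacobi field} is a solution of $Ju=0$.

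\begin{proper}\label{P-basic}
We shall use the following classical facts.
\begin{enumerate}
\item Under a variation with normal velocity $u$, the derivative of the mean curvature is $Ju$. In particular, $\bra\cK,N\ket$ is a Jacobi field for any Killing field $\cK$.
\item Under any such variation, the area $\cA$ and the swept volume $\cV$ satisfy $\cV'(0)=\int_\Sigma u$, $\cA'(0)=h\int_\Sigma u$ and $(\cA-h\cV)''(0)=Q(u)$ (\cite{BCE88}, Lemma~2.1 and Proposition~2.5).
\item If a domain carries a positive Jacobi field, then $Q\ge0$ on the functions which vanish outside this domain (\cite{FCS80}, Theorem~1).
\item If $\Sigma$ has index at most one, a Jacobi field which changes sign is a second eigenfunction, so it has exactly two nodal domains (Courant's theorem).
\end{enumerate}
\end{proper}

\section{Examples of hypersurfaces with index one in $\MM^n\times\R$}\label{S-ex}

Throughout this section, $\epsilon=\pm1$, $n\ge2$, and $B=\R$ with coordinate $t$.

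\subsection{Rotation spheres}

Consider a curve $(r,t)$ parametrized by arc length, with $\dot r=-\sin\theta$ and $\dot t=\cos\theta$. The rotation hypersurface which it generates has unit normal $N=\cos\theta\,\partial_r+\sin\theta\,\partial_t$ and mean curvature
\begin{equation}\label{E-h}
h=\dot\theta+m\,\frac{s'}{s}\cos\theta .
\end{equation}
Define
\[
v(r):=\int_0^rs^m,\qquad \varphi:=\frac{v}{s^m},\qquad z:=\varphi'=1-m\,\frac{s'}{s}\,\varphi .
\]
When $h$ is constant, \eqref{E-h} has the first integral
\begin{equation}\label{E-first}
s^m(r)\cos\theta-h\,v(r)=\text{constant}.
\end{equation}

\begin{prop}\label{P-phi}
The function $\varphi$ is smooth and odd near $0$, with $\varphi'(0)=1/n$.
\begin{enumerate}
\item If $\epsilon=-1$, then $0<z<1$ and $\varphi$ maps $[0,\infty[$ onto $[0,1/m[$.
\item If $\epsilon=1$, then $0<z<1$ on $[0,\pi/2[$, $z>1$ on $]\pi/2,\pi[$, and $\varphi$ maps $[0,\pi[$ onto $[0,\infty[$.
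\end{enumerate}
\end{prop}

\pf On the interval where $s'>0$, the function $s/s'$ increases. Hence $mv=\int_0^r(s/s')(s^m)'<(s/s')\,s^m$, which means that $z>0$. The other assertions are read off the definitions. \qed

Take $h>m$ if $\epsilon=-1$, and $h>0$ if $\epsilon=1$. When the constant in \eqref{E-first} is zero, we have $\cos\theta=h\varphi(r)$ and $\dot\theta=hz>0$. The generating curve is therefore, up to a vertical translation,
\begin{equation}\label{E-sphere}
r=\varphi^{-1}\Big(\frac{\cos\theta}{h}\Big),\q\quad t=\int_0^\theta\frac{\cos\theta}{h\,z(r)}\,d\theta,\qquad |\theta|\le\frac{\pi}{2}.
\end{equation}
It generates a smooth embedded sphere $\cS_h$, which depends smoothly on $h$. These are the spheres of \cite{HH89,Pe04}.

\subsection{Rotation spheres, stability properties}

\begin{thm}\label{T-spheres}
The spheres $\cS_h$ have the following properties.
\begin{enumerate}
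\item They all have index $1$.
\item In $\HH^n\times\R$, the area of $\cS_h$ has negative derivative in $h$, and every $\cS_h$ is stable.
\item In $\Ss^n\times\R$, there is a number $h_n>0$ such that this derivative is positive for $h<h_n$ and negative for $h>h_n$. The sphere $\cS_h$ is stable if and only if $h\ge h_n$.
\end{enumerate}
\end{thm}

\textbf{Remark.} The stability in Assertion 2, and the fact that stability is governed by the derivative of the area, are in \cite{LEN23}. We include the short proofs. The new point is the uniqueness of the critical value $h_n$ for $n\ge3$.

We need a lemma. Use $\tau:=\varphi(r)$ as variable, and put
\[
D:=\tau\frac{d}{d\tau}=\frac{\varphi}{z}\frac{d}{dr},\qquad g:=Dv=\frac vz,\qquad G:=\tau^2(Dg+g).
\]

\begin{lem}\label{L-G}
If $\epsilon=-1$, then $G>0$. If $\epsilon=1$, there is a number $\tau_0$ such that $G$ is positive on $]0,\tau_0[$, and negative and decreasing on $]\tau_0,\infty[$.
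\end{lem}

\pf Let $y:=-1-Dg/g$, so that $G=-\tau^2gy$. Since $Dg/g=(1-Dz)/z$, we have
\begin{equation}\label{E-Dz}
Dz=1+z+zy ,
\end{equation}
and $y$ tends to $-(n+1)$ at $r=0$. From $s^{-2}=(s'/s)^2+\epsilon$, we obtain
\[
z\,Dz=\varphi\varphi''=-z(1-z)+\frac{(1-z)^2}{m}+\epsilon m\tau^2 .
\]
With \eqref{E-Dz}, this becomes $z^2y+2z-(1-z)^2/m=\epsilon m\tau^2$. Apply $D$, use $D\tau^2=2\tau^2$, and eliminate $\tau^2$ and $Dz$. The result is
\begin{equation}\label{E-Dy}
Dy=-2y^2+\frac2m\,y-\Big(4+\frac2m\Big)\frac yz+2\kappa\,\frac{z-1}{z^2},\qquad \kappa:=1+\frac2m\in\,]1,3].
\end{equation}

We view \eqref{E-Dy} as a linear equation for $y$, whose source term has the sign of $z-1$. Hence $y$ stays negative as long as $z\le1$. This settles the case $\epsilon=-1$.

Let now $\epsilon=1$. We know that $y<0$ for $r\le\pi/2$. For $r>\pi/2$, we have $Dy>0$ at every zero of $y$, so that there is at most one zero. The positive function $\tau g=v\varphi/z$ is at most $v/(m|\cot r|)$ for $r>\pi/2$, so it tends to $0$ at $r=\pi$. Since $D(\tau g)=-\tau gy$, the function $y$ is positive somewhere. Thus $y$ has exactly one zero $\tau_0$, and $y>0$ beyond it.

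Introduce $y_*:=\kappa(z-1)/(3z)$. Equation \eqref{E-Dy} can be rewritten as
\begin{equation}\label{E-Dy2}
Dy+y(1-y)=3y(y_*-y)+\frac{6y_*-3y}{z}.
\end{equation}
At a point where $y=y_*$, Equations \eqref{E-Dz} and \eqref{E-Dy2} give
\[
\frac{9z^2}{\kappa}\,(Dy_*-Dy)=6+(3-\kappa)(z-1)(z-2)>0 .
\]
As $y<0=y_*$ at $r=\pi/2$, it follows that $y<y_*$ for all $r\ge\pi/2$. For $\tau>\tau_0$ we thus have $0<y<y_*$, and the right-hand side of \eqref{E-Dy2} is positive. Therefore $DG=-\tau^2g\,\big(Dy+y(1-y)\big)<0$. \qed

\noindent\textbf{Proof of Theorem \ref{T-spheres}.} \emph{Assertion 1.} We follow the scheme used for catenoids in \cite{BS08}. Vertical and horizontal translations give the Jacobi fields $\sin\theta$ and $\omega_a\cos\theta$. The first one changes sign, so the index is at least $1$.

Decompose functions into spherical harmonics in $\omega$. On functions $f(\theta)\,\omega_a$, the least eigenvalue of $J$ is attained for some $f\ge0$. Such an eigenfunction is not orthogonal to $\omega_a\cos\theta$, so this eigenvalue is $0$. Harmonics of higher degree only increase $Q$. Hence negative eigenvalues come from functions of $\theta$ alone.

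If there were two of them, the second eigenfunction would vanish at some $\theta_0$, which we may take non-negative by symmetry. Its restriction to $\{\theta>\theta_0\}$ would make $Q$ negative. This contradicts Property~\ref{P-basic}\,(3), because $\sin\theta>0$ there.

\emph{Assertions 2 and 3, area.} Put $R:=1/h$. On $\cS_h$ we have $\cos\theta=\tau/R$, and $s^m\,dr=g\,d\tau/\tau$. The area is therefore
\[
\cA(R)=2|S^m|\int_0^1g(Ru)\,\frac{du}{u\sqrt{1-u^2}} .
\]
Differentiate in $R$, write $\frac{1}{u\sqrt{1-u^2}}=\frac{u}{\sqrt{1-u^2}}+\frac{\sqrt{1-u^2}}{u}$, and integrate the second term by parts, using $g(0)=0$. We find
\begin{equation}\label{E-area}
\frac{R^3\cA'(R)}{2|S^m|}=\int_0^1G(Ru)\,\frac{du}{u\sqrt{1-u^2}} .
\end{equation}
By Lemma~\ref{L-G}, this is positive if $\epsilon=-1$, and also if $\epsilon=1$ and $R\le\tau_0$. For $\epsilon=1$ and $R>\tau_0$, it equals
\[
\int_0^{\tau_0}\frac{G(\tau)}{\sqrt{1-\tau^2/R^2}}\,\frac{d\tau}{\tau}+\int_{\tau_0/R}^1G(Ru)\,\frac{du}{u\sqrt{1-u^2}} .
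\]
By Lemma~\ref{L-G} again, both terms decrease strictly with $R$, and the second one tends to $-\infty$. So $\cA'(R)$ vanishes at exactly one value $R=1/h_n$, where it passes from positive to negative.

\emph{Assertions 2 and 3, stability.} Let $w$ be the normal velocity of the family $h\mapsto\cS_h$. Then $Jw=1$ and $d\cA/dh=h\int w$.

If $\int w<0$, then $Q(w)<0$, and every function with mean zero is $Q$-orthogonal to $w$. Since the index is $1$, the sphere is stable.

If $\int w>0$, let $f>0$ be a first eigenfunction. The function $u:=f-(\int f/\int w)\,w$ has mean zero, and $Q(u)=Q(f)-(\int f)^2/\int w<0$. The sphere is unstable.

Finally, $\cS_{h_n}$ is stable as a limit of stable spheres. \qed

\section{Index one and rotational symmetry in $\MM^n\times B$}\label{S-sym}

\begin{thm}\label{T-main}
Let $n\ge3$ and let $B$ be any Riemannian manifold. Let $\Sigma\looparrowright\MM^n\times B$ be a closed connected two-sided hypersurface with constant mean curvature and index at most one. There is a point $p\in\MM^n$ with the following properties.
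\begin{enumerate}
\item The group $SO(n)$ of rotations about $p$ acts on $\Sigma$, and the immersion is equivariant.
\item Either $\epsilon=1$ and $N$ is everywhere tangent to $B$, or $N$ can be chosen so that $\bra N,\partial_r\ket>0$ off the axis. In the second case, the part of $\Sigma$ off the axis is connected.
\item If $\epsilon\le0$, the immersion extends to an immersion in codimension zero of a compact connected manifold $\Omega$ with boundary $\Sigma$.
\end{enumerate}
\end{thm}

For $p\in\MM^n$, let $\alpha\in[0,1]$ denote the squared length of the component of $N$ tangent to the orbits. Our test functions are the Lipschitz functions
\[
u_a:=\bra Y_a,N\ket,\qquad a\in T_p\MM^n .
\]
The axis has codimension $n\ge3$ in $\Mh$, so it meets $\Sigma$ in a set of measure zero.

\begin{prop}\label{P-trace}
Let $n\ge3$. For any $p$ and any unit vector $a\in T_p\MM^n$,
\begin{equation}\label{E-Qa}
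Q(u_a)=\int_\Sigma\Big(-\alpha(n-3+\alpha)\,\omega_a^2+\alpha(1-\omega_a^2)-m\,\frac{u_a^2}{s^2}\Big).
\end{equation}
If $a_1,\dots,a_n$ is an orthonormal basis, then
\begin{equation}\label{E-trace}
\sum_{i=1}^nQ(u_{a_i})=-\int_\Sigma\alpha\,(n-3+\alpha).
\end{equation}
\end{prop}

\noindent\textbf{Proof of Proposition \ref{P-trace}.}

\textbf{Fact 1.} Let $Y$ be a smooth vector field on $\Mh$, with flow $F_\tau$, and let $j(\tau)$ be the Jacobian of $F_\tau$ along $\Sigma$. Then
\begin{equation}\label{E-flow}
Q(\bra Y,N\ket)=\int_\Sigma\Big(j''(0)-\dv_\Sigma\big((\dv Y)\,Y\big)\Big).
\end{equation}

Indeed, $\cA''(0)=\int_\Sigma j''(0)$. Since the flow preserves $Y$, we have $\cV'(\tau)=\int_\Sigma\det(dF_\tau)\bra Y,N\ket$, and hence $\cV''(0)=\int_\Sigma(\dv Y)\bra Y,N\ket$. It remains to use Property~\ref{P-basic}\,(2) and the identity $\int_\Sigma\dv_\Sigma Z=h\int_\Sigma\bra Z,N\ket$ for $Z=(\dv Y)Y$.

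\textbf{Fact 2.} Formula \eqref{E-flow} holds for $Y=Y_a$.

Apply it to $Y^\delta:=\chi(s(r)/\delta)\,Y_a$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty[$. Near the axis, $|Y^\delta|\le Cs$, $|\nabla Y^\delta|\le C$ and $|\nabla^2Y^\delta|\le C/s$, uniformly in $\delta$. The integrand in \eqref{E-flow} is at most $C(|Y|^2+|\nabla Y|^2+|Y||\nabla^2Y|)$ in absolute value, so it stays bounded. Moreover $Y^\delta=Y_a$ outside sets whose measure in $\Sigma$ tends to zero. Thus the integrals converge, and $\bra Y^\delta,N\ket\to u_a$ in $H^1(\Sigma)$.

\textbf{Fact 3.} For $Y=Y_a$, we have off the axis
\begin{align}
j'(0)&=-(m-\alpha)\,\omega_a,\label{E-j1}\\
j''(0)&=\big((m-\alpha)^2+2\alpha(1-\alpha)\big)\,\omega_a^2-(m-\alpha)(1-\omega_a^2).\label{E-j2}
\end{align}

The Hessian of $\omega_a$ on $S^m$ is $-\omega_ag_S$. So $F_\tau$ maps each orbit conformally to itself, with a factor $e^{\mu}$ such that $\partial_\tau\mu=-\omega_a\circ F_\tau$. In particular $\mu'(0)=-\omega_a$ and $\mu''(0)=-(1-\omega_a^2)$. The differential $dF_\tau$ is an isometry on the orthogonal complement of the orbits, and preserves this complement. It follows that
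\[
j=e^{m\mu}\big(1-\alpha+\alpha e^{-2\mu}\big)^{1/2}.
\]
At $\mu=0$, the first two derivatives of $\log j$ with respect to $\mu$ are $m-\alpha$ and $2\alpha(1-\alpha)$. This gives \eqref{E-j1} and \eqref{E-j2}.

We can now conclude. Since $\dv_\Sigma Y_a=j'(0)$, Formulas \eqref{E-Y} and \eqref{E-j1} yield
\[
-\dv_\Sigma\big((\dv Y_a)Y_a\big)=m\dv_\Sigma(\omega_aY_a)=m\Big(-(m-\alpha)\,\omega_a^2+1-\omega_a^2-\frac{u_a^2}{s^2}\Big).
\]
Add \eqref{E-j2}. The coefficient of $1-\omega_a^2$ is $\alpha$, and the remaining coefficient of $\omega_a^2$ is
\[
-\alpha(m-\alpha)+2\alpha(1-\alpha)=-\alpha(n-3+\alpha).
\]
This proves \eqref{E-Qa}. For \eqref{E-trace}, use $\sum_i\omega_{a_i}^2=1$, $\sum_i(1-\omega_{a_i}^2)=m$ and $\sum_iu_{a_i}^2=s^2\alpha$. \qed

\noindent\textbf{Proof of Theorem \ref{T-main}.} Let $f$ be a first eigenfunction of $J$. By assumption, $Q(u)\ge0$ whenever $\int_\Sigma fu=0$. Define a vector field $V$ on $\MM^n$ by
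\[
\bra V(p),a\ket:=\int_\Sigma f\,u_a,\qquad a\in T_p\MM^n .
\]
It is continuous, because $Y_a$ depends continuously on $(p,a)$ and on the point where it is evaluated.

\emph{Claim 1. The field $V$ has a zero.}

Suppose first that $\epsilon=1$, and identify $T_p\Ss^n$ and $T_{-p}\Ss^n$ with $p^\perp\subset\R^{n+1}$. Changing $p$ to $-p$ changes $r$ to $\pi-r$ and leaves $\omega$ and $Y_a$ unchanged. Hence $V(-p)=V(p)$. If $V$ had no zero, the map $V/|V|:\Ss^n\to\Ss^n$ would be homotopic to the identity, since $V(p)\perp p$. But a map which factors through the projective space has even degree.

Suppose now that $\epsilon\le0$. Fix $o\in\MM^n$ and, for $p\ne o$, let $a\in T_p\MM^n$ be the unit vector pointing to $o$. We show that $Q(u_a)<0$ when $p$ is far enough from $o$. By \eqref{E-Qa} and $n\ge3$,
\[
Q(u_a)\le\int_\Sigma(1-\omega_a^2)-\int_\Sigma\alpha^2\omega_a^2 .
\]
When $p$ tends to infinity, $\omega_a$ tends to $1$ uniformly on $\Sigma$. It is therefore enough to see that $\int_\Sigma\alpha^2$ stays away from zero.

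Assume that this integral tends to zero along a divergent sequence $p_k$. Along a subsequence, $\partial_r$ converges, uniformly on compact sets, to the unit normal of a family of parallel horospheres (hyperplanes if $\epsilon=0$). In the limit, $N$ is orthogonal to these horospheres at every point. The Killing fields which translate along them are then tangent to $\Sigma$. This is impossible, since their orbits are unbounded and $\Sigma$ is compact.

Consequently $\bra V(p),a\ket\ne0$ for all $p$ on a large geodesic sphere centred at $o$. So $V$ is transverse to this sphere, and it has a zero inside by Brouwer's theorem.

\emph{Assertion 1.} Let $p$ be a zero of $V$. Then $Q(u_a)\ge0$ for all $a$, and \eqref{E-trace} forces $\alpha\equiv0$. The Killing fields of the rotations about $p$ are thus tangent to $\Sigma$. As $\Sigma$ is compact, they integrate to an action of the universal cover of $SO(n)$ on $\Sigma$, for which the immersion is equivariant.

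Let $\Sigma^*$ be the part of $\Sigma$ off the axis. Each orbit in $\Sigma^*$ covers $S^m$, which is simply connected, so it is mapped diffeomorphically. Therefore the action descends to $SO(n)$, and $\Sigma^*=\Gamma\times S^m$, where $\Gamma:=\Sigma^*/SO(n)$. The points of $\Sigma$ on the axis are fixed.

\emph{Assertion 2.} The function $\nu:=\bra N,\partial_r\ket$ on $\Sigma^*$ is defined on $\Gamma$. By \eqref{E-K} and $\alpha\equiv0$, the Jacobi field $\bra\cK_a,N\ket$ equals $\nu\,\omega_a$ on $\Sigma^*$. It vanishes on the axis, by continuity.

If $\nu\equiv0$, then $N$ is tangent to $B$. This cannot happen when $\epsilon\le0$, because $|\nu|=1$ at a maximum of $r$.

Otherwise, take $a\neq 0$. The Jacobi field $\nu\,\omega_a$ changes sign, and each component of $\{\nu\ne0\}\subset\Gamma$ gives two nodal domains. By Property~\ref{P-basic}\,(4), this set is connected, and we may assume that $\nu\ge0$. By unique continuation, $\nu$ vanishes identically on no component of $\Gamma$, so $\Gamma$ is connected. The strong maximum principle on $\{\omega_a>0\}$ then gives $\nu>0$.

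\emph{Assertion 3.} Since $\nu>0$, the projection $\Gamma\to B$ is a local diffeomorphism. Consider a point of $\Sigma$ on the axis. The vector $N$ at this point is fixed by $SO(n)$, so it is tangent to $B$. Choose normal coordinates $x$ at $p$, and local coordinates $(b_0,b)$ on $B$ with $\partial_{b_0}=N$ at our point. Near it, $\Sigma$ is a graph $b_0=\Phi(|x|^2,b)$ with $\Phi$ smooth.

For a unit vector $a$, the Jacobi field $\bra\cK_a,N\ket$ is a positive function times $-\bra x,a\ket\,\partial_1\Phi$. It is positive on $\{\bra x,a\ket>0\}$ and vanishes on $\{\bra x,a\ket=0\}$. Hopf's boundary lemma gives $\partial_1\Phi(0,b)<0$. So $\Sigma$ is locally given by an equation $r^2=U(b_0,b)$, with $U$ smooth and $dU\ne0$.

It follows that $\overline\Gamma:=\Sigma/SO(n)$ is a compact manifold with (possibly empty) boundary, immersed in $B$ in codimension zero. The function $U:=r^2$ is smooth on $\overline\Gamma$, positive in the interior, and vanishes with non-zero differential on the boundary. The set
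\[
\Omega:=\{(x,q)\in\MM^n\times\overline\Gamma\ |\ r^2(x)\le U(q)\}
\]
has the required properties. \qed

\textbf{Remarks.}
\begin{enumerate}
\item When $B$ is a point, we recover the theorem of \cite{BC84,BCE88} in ambient dimension at least $3$.
\item For $n=2$, the integrand $-\alpha(n-3+\alpha)$ in \eqref{E-trace} becomes $\alpha(1-\alpha)\ge0$. This is the reason for the assumption $n\ge3$.
\end{enumerate}

\section{Applications}\label{S-app}

We begin with the classification announced in the introduction.

\begin{thm}\label{T-class}
Let $n\ge3$, and let $\Sigma$ be a closed connected two-sided immersed hypersurface with constant mean curvature.
\begin{enumerate}
\item In $\HH^n\times\R$, the following are equivalent: $\Sigma$ is stable; $\Sigma$ has index at most one; $\Sigma$ is congruent to a sphere $\cS_h$, $h>n-1$.
\item In $\Ss^n\times\R$, $\Sigma$ has index at most one if and only if it is a slice $\Ss^n\times\{t\}$ or is congruent to a sphere $\cS_h$, $h>0$.
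\item In $\Ss^n\times\R$, $\Sigma$ is stable if and only if it is a slice or is congruent to a sphere $\cS_h$ with $h\ge h_n$.
\end{enumerate}
\end{thm}

\pf On a slice of $\Ss^n\times\R$ we have $J=-\Delta$, so slices are stable. In view of Theorem~\ref{T-spheres}, we only have to show that $\Sigma$ is a slice or a sphere $\cS_h$ when its index is at most one.

Apply Theorem~\ref{T-main}. If $N$ is vertical everywhere, $\Sigma$ covers a slice, and hence is a slice. Otherwise, $\Sigma$ is generated by a connected curve along which $\dot t=\cos\theta>0$. By compactness, this curve is an arc with both ends on the axis. At each end, the constant in \eqref{E-first} equals $-h\,v(r)$.

If $\epsilon=1$ and the ends lie on $\{r=0\}$ and $\{r=\pi\}$, both the constant and $h$ vanish. Then $\cos\theta\equiv0$, a contradiction. So, after changing $p$ to $-p$ and $N$ to $-N$ if necessary, both ends lie on $\{r=0\}$ and the constant is zero. We obtain $\cos\theta=h\varphi(r)$, whence $h>0$ and $\dot\theta=hz>0$. Thus $\theta$ increases from $-\pi/2$ to $\pi/2$, the curve is \eqref{E-sphere}, and $\Sigma=\cS_h$. \qed

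By \cite{Pe04}, an isoperimetric region in $\Ss^n\times\R$ is either a product $\Ss^n\times[t_0,t_1]$ or a region bounded by a sphere $\cS_h$.

\begin{cor}\label{C-iso}
For $n\ge2$ and any prescribed volume, there is, up to isometry, at most one isoperimetric region in $\Ss^n\times\R$ which is bounded by a sphere $\cS_h$.
\end{cor}

\pf Two such spheres are stable and have the same area. By Theorem~\ref{T-spheres}, their mean curvatures lie in $[h_n,\infty[$, where the area is strictly decreasing. \qed

We next turn to products with several factors. For \emph{embedded} hypersurfaces, the symmetry below is due to W.-T.~Hsiang and W.-Y.~Hsiang \cite{HH89}.

\begin{thm}\label{T-prod}
Let $X=X_1\times\dots\times X_k$, where each $X_i$ is a Euclidean space or a real hyperbolic space (of any curvature) of dimension $n_i$. Assume that $n_1\ge3$. Let $\Sigma\looparrowright X$ be a closed connected two-sided hypersurface with constant mean curvature and index at most one. Then there is a point $o\in X$ such that $\Sigma$ is an embedded sphere, star-shaped with respect to $o$, and invariant under the group $O(n_1)\times\dots\times O(n_k)$ fixing $o$.
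\end{thm}

\pf After rescaling, Theorem~\ref{T-main} gives an immersion $F:\Omega\to X$ with $\partial\Omega=\Sigma$. Let $N$ point outwards. We use Alexandrov's reflection method \cite{Al62} inside $\Omega$.

Let $\gamma$ be a geodesic in one factor, and let $\cK$ be the Killing field of the translations along $\gamma$, extended to $X$. Let $P_\lambda=\{\xi=\lambda\}$ be the totally geodesic hypersurfaces orthogonal to $\gamma$, where $\cK\xi=1$. Let $\sigma_\lambda$ be the reflection in $P_\lambda$.

Call $\lambda$ \emph{admissible} if two conditions hold at each point $q\in\Sigma$ with $\xi(q)>\lambda$. First, $\bra\cK,N\ket>0$ at $q$. Second, the arc of the orbit of $\cK$ from $F(q)$ back to $\sigma_\lambda F(q)$ lifts to a path starting at $q$ and lying, after $q$, in the interior of $\Omega$. Values close to $\max_\Sigma\xi$ are admissible. Let $\lambda_0$ be the least number such that all larger values are admissible.

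For $\lambda=\lambda_0$ the lifts still exist in $\Omega$. Their end points define an immersion $\rho:\Sigma\cap\{\xi>\lambda_0\}\to\Omega$ such that $F\circ\rho=\sigma_{\lambda_0}\circ F$. By the minimality of $\lambda_0$, either some $\rho(q)$ lies on $\Sigma$, or $\bra\cK,N\ket$ vanishes at a point of $\Sigma\cap\{\xi=\lambda_0\}$. By the maximum principle, in its interior or boundary form, $\rho$ maps a component $\Sigma_+$ of $\Sigma\cap\{\xi>\lambda_0\}$ into $\Sigma$. Then $\Sigma$ is orthogonal to $P_{\lambda_0}$ along $\partial\Sigma_+$, and $\overline{\Sigma_+}\cup\rho(\Sigma_+)$ is open and closed in $\Sigma$. Hence $F(\Sigma)$ is invariant under $\sigma_{\lambda_0}$, and $\bra\cK,N\ket$ has the sign of $\xi-\lambda_0$ on $\Sigma$.

Let $o$ be the circumcentre of $F(\Sigma)$. It lies on every $P_{\lambda_0}$ found above. Letting $\gamma$ run through the geodesics issuing from the components $o_i$ of $o$, we obtain the invariance. We also obtain $\bra\partial_{r_i},N\ket>0$ wherever $r_i>0$, where $r_i$ is the distance to $o_i$ in $X_i$. The point $o$ is not in $F(\Sigma)$, for $N$ would be orthogonal there to all the fields $\cK$.

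The radial field $\sum_ir_i\partial_{r_i}$ is therefore transverse to $\Sigma$. The radial projection from $\Sigma$ to the unit sphere of $T_oX$ is a covering map, and hence a diffeomorphism. \qed

Our last application concerns hypersurfaces with boundary. A \emph{capillary hypersurface} in the slab $\R^n\times[0,1]$ is a compact connected two-sided immersed hypersurface $\Sigma$ with constant mean curvature $h$, whose boundary lies in the walls $\R^n\times\{i\}$, $i=0,1$, and which meets them at constant angles $\beta_i\in\,]0,\pi[$. It is a critical point of
\[
E:=\cA-\cos\beta_0\,\cW_0-\cos\beta_1\,\cW_1-h\cV ,
\]
where $\cW_i$ is the area swept by $\partial\Sigma$ in the wall $\R^n\times\{i\}$. For variations which keep $\partial\Sigma$ in the walls, $E''(0)$ is a quadratic form $Q(u)$ in the normal velocity, continuous on $H^1(\Sigma)$. Stability means that $Q(u)\ge0$ whenever $\int_\Sigma u=0$ (see \cite{RS97,AS16}).

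\begin{thm}\label{T-slab}
For $n\ge3$, a stable capillary hypersurface in $\R^n\times[0,1]$ is a rotation hypersurface about a vertical axis.
\end{thm}

\pf Let $Y$ be a smooth vector field on $\R^n$, regarded as a horizontal field on the slab, and put $Z:=(\dv Y)Y$. The flow of $Y$ preserves the walls, with Jacobian $\det(dF_\tau)$ on each of them. As in Fact~1, the second derivatives of $\cV$ and $\cW_i$ along this flow equal their first variations along $Z$. The first variation of $E$ along $Z$ is zero, and that of $\cA$ is $\int_\Sigma\dv_\Sigma Z$. Hence \eqref{E-flow} holds for $\Sigma$, and so does Proposition~\ref{P-trace}.

Claim~1 now applies with $f=1$. Indeed, a horizontal translation field tangent to $\Sigma$ would also be tangent to $\partial\Sigma$, because $\Sigma$ is transverse to the walls, and this again contradicts compactness. At a zero $p$ of $V$, Formula \eqref{E-trace} gives $\alpha\equiv0$. The rotation fields about $\{p\}\times\R$ are then tangent to $\Sigma$ and to $\partial\Sigma$, so that $\Sigma$ is invariant. \qed

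\end{document}
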